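\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\AAA}{\mathcal A}
\newcommand{\eps}{\varepsilon}

\title{Sharp Hardy inequalities and rectifiability}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2010]{26D10, 28A75, 35J92, 35R35}
\keywords{Hardy inequality, distance function, $p$-harmonic measure, rectifiability.}

\begin{document}

\begin{abstract}
We consider open sets of $\R^N$ on which the $L^p$ Hardy inequality holds with the constant of the half-space, possibly only locally and up to a lower order term. For every $p\ge2$, and with no other assumption on the set, we prove that the $p$-harmonic measure is then carried by countably many Lipschitz graphs and has a density in $L^{p/(p-1)}_{\rm loc}$. At almost every point for this measure, the set has an inner tangent half-space. In particular, a bounded set with purely unrectifiable boundary always has a strictly smaller Hardy constant. For $p=2$ we also obtain uniform rectifiability of Ahlfors regular boundaries, and we show that the main result fails for every smaller constant.
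\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The Hardy constant}
Let $N\ge2$ and $1<p<\infty$. Given an open set $\Omega\subsetneq\R^N$, write $d_\Omega$ for the distance from its complement. The {\it Hardy constant} of $\Omega$ is
\[
\mathfrak h_p(\Omega)=\inf_{u\in C_0^\infty(\Omega)}\left\{\int_\Omega|\nabla u|^p\,dx\,:\,\int_\Omega\frac{|u|^p}{d_\Omega^p}\,dx=1\right\}.
\]
In the work \cite{BPZ} of Brasco, Prinari and Zagati, this is the quantity that converts summability of $d_\Omega$ into Sobolev embeddings when $p>N$. They also prove that $\mathfrak h_p(\Omega)^{1/p}\to1$ as $p\to\infty$, so that the geometry of $\Omega$ disappears in the limit. We want to understand what $\mathfrak h_p(\Omega)$ says about $\partial\Omega$ when $p$ is fixed.

The reference value is that of a half-space,
\[
c_p=\left(\frac{p-1}{p}\right)^p.
\]
We say that $\Omega$ satisfies the {\it sharp Hardy inequality} in an open set $U\subseteq\R^N$ if there is $\Lambda\ge0$ such that
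\begin{equation}\label{H}
c_p\int_\Omega\frac{|u|^p}{d_\Omega^p}\,dx\le\int_\Omega|\nabla u|^p\,dx+\Lambda\int_\Omega|u|^p\,dx,\qquad\mbox{for every }u\in C_0^\infty(\Omega\cap U).
\end{equation}
Many sufficient conditions are known. One can take $U=\R^N$ and $\Lambda=0$ if $\Omega$ is convex \cite{MMP}, or if $d_\Omega$ is superharmonic \cite{BFT}. For $p=2$, this is also possible for planar sectors of angle up to about $4.856$ \cite{D1}, and for other families of nonconvex sets \cite{Av,BT}. Still for $p=2$, Brezis and Marcus \cite{BM} proved \eqref{H} on every bounded $C^2$ domain, with a suitable $\Lambda$. See \cite{Ba,D2} for surveys.

It is natural to ask whether some regularity of the boundary is {\it necessary}. There are reasons to doubt it. Boundaries of large dimension enlarge the range of validity of weighted Hardy inequalities \cite{KL}. Moreover, for a boundary of interior Minkowski dimension $D>N-2$, the bound $\mathfrak h_2(\Omega)\le(D-N+2)^2/4$ of \cite[Theorem 10]{D2} gives no obstruction once $D\ge N-1$. In discussing a conjecture of Davies \cite{D1}, Robinson \cite[Remark 3.6]{Ro} even raised the possibility that the von Koch snowflake has a weak Hardy constant larger than $1/4$.

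\subsection{Main results}
We will show that, for $p\ge2$, inequality \eqref{H} alone produces a regular structure on the boundary. Let $G\ge0$ be $p$-harmonic in $\Omega\cap U$ and vanish on $\partial\Omega\cap U$, and let $\mu=\Delta_pG$ be the associated $p$-harmonic measure. If $p=2$ and $G$ is a Green function, this is the usual harmonic measure. Theorem \ref{main} states that
\[
\eqref{H}\qquad\Longrightarrow\qquad\mu=k\,\HH^{N-1}|_\Sigma,\quad\mbox{with }\Sigma\mbox{ rectifiable and }k\in L^{\frac p{p-1}}_{\rm loc}(\HH^{N-1}|_\Sigma).
\]
In addition, at $\mu$-almost every point $\Omega$ contains truncated cones with opening arbitrarily close to that of a half-space, and $G$ has a first order expansion. Nothing is assumed on the regularity, the dimension, the thickness or the topology of $\partial\Omega$.

One consequence involves neither $G$ nor $\mu$. If $\R^N\setminus\Omega$ has positive $p$-capacity, then
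\[
\partial\Omega\mbox{ is purely unrectifiable}\qquad\Longrightarrow\qquad\mathfrak h_p(\Omega)<\left(\frac{p-1}p\right)^p,
\]
see Corollary \ref{piece}. The capacity assumption is automatic when $\Omega$ is bounded, and for {\it every} $\Omega$ when $p>N$. For the snowflake, even the weak Hardy constant is strictly less than $c_p$ (Corollary \ref{koch}). For $p=2$, $N\ge3$ and a bounded domain with Ahlfors regular boundary and interior corkscrew points, we also get (Corollary \ref{UR})
\[
\eqref{H}\mbox{ with }U=\R^N\qquad\Longrightarrow\qquad\partial\Omega\mbox{ is uniformly rectifiable}.
\]
The exact value of the constant is essential. There is a Jordan domain on which \eqref{H} holds, for $p=2$, with {\it any} constant $h<1/4$ in place of $1/4$, and whose harmonic measure is singular with respect to length (Example \ref{example}).

\begin{rem}[Comparison with previous results, Hardy's inequality]
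The closest earlier work we know is by Davies \cite{D3}, who derived from Hardy's inequality the sharp $L^2$ boundary decay of functions in the domain of the Dirichlet Laplacian. The first estimate of Proposition \ref{weighted}, for $p=2$, $a=1$ and constant $\rho$, is a local form of his result, and we use the same method of Agmon weights. To obtain geometric information we also need variable $\rho$, exponents $a<1$, and a remainder term. We are not aware of earlier results deducing rectifiability from the value of a Hardy constant.
\end{rem}

\begin{rem}[Comparison with previous results, harmonic measure]
By \cite{AHM}, harmonic measure is rectifiable on any set of finite $\HH^{N-1}$ measure on which it is absolutely continuous. Here neither finiteness nor absolute continuity is assumed. Finiteness is a real issue, since harmonic measure can have dimension larger than $N-1$ when $N\ge3$ \cite{Wo}. We do not use \cite{AHM}, and our proof covers all $p\ge2$ at once. Section \ref{sec5} borrows the subharmonicity of powers of the gradient from Stein and Weiss \cite{SW} (see \cite{ALV} for a nonlinear counterpart), and the cut-off argument from Cheng and Yau \cite{CY}.
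\end{rem}

\subsection{Plan of the paper}
Section \ref{sec2} collects notation and standard facts. Section \ref{sec3} contains the only place where \eqref{H} is used, a weighted estimate for $G$. In Section \ref{sec4} we study the set $\Sigma$ where $G$ grows linearly, and in Section \ref{sec5} we show that $\Sigma$ carries $\mu$. The main results are stated and proved in Section \ref{sec6}. The Appendix contains the example.

\section{Preliminaries}\label{sec2}

\subsection{Notation}
From now on $2\le p<\infty$, and we set
\[
q=p-1,\qquad d=d_\Omega,\qquad\HH=\HH^{N-1}.
\]
The open ball with center $x$ and radius $r$ is $B_r(x)$, and $B_r=B_r(0)$. We write $t_\pm=\max\{\pm t,0\}$. Unless otherwise stated, $C$ and $c$ are positive constants depending only on $N$ and $p$.

A set is {\it rectifiable} if countably many rotated Lipschitz graphs cover it, up to an $\HH$-null set. It is {\it purely unrectifiable} if it meets each such graph in an $\HH$-null set. For a Radon measure $\lambda$, we denote by $\Theta^*(\lambda,\xi)$ and $\Theta_*(\lambda,\xi)$ the upper and lower limits of $r^{1-N}\lambda(B_r(\xi))$ as $r\to0$. The {\it blow-ups} of $\lambda$ at $\xi$ are the weak limits of $r_j^{1-N}\lambda(\xi+r_j\,\cdot)$ with $r_j\to0$.

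Besides the Vitali covering lemma and the Besicovitch differentiation theorem, we need two facts from \cite[Theorem 6.9 and Chapter 16]{Ma}.
\begin{itemize}
\item[(A)] Let $E$ be a Borel set and $0<t<\infty$. If $\Theta^*(\lambda,\cdot)\le t$ on $E$, then $\lambda(E)\le Ct\,\HH(E)$. If $\Theta^*(\lambda,\cdot)\ge t$ on $E$, then $\lambda(E)\ge ct\,\HH(E)$.
\item[(B)] (Marstrand--Mattila criterion) Suppose that at $\lambda$-a.e.\ point we have $0<\Theta_*\le\Theta^*<\infty$, and every blow-up is a multiple of $\HH$ on a hyperplane through the origin. Then $\lambda=k\,\HH|_E$ with $E$ rectifiable. Moreover, at $\lambda$-a.e.\ $\xi$ the blow-up is unique, and its multiplicity is $k(\xi)$.
\end{itemize}

\subsection{The $p$-harmonic measure}
\begin{defn}
A function $G\in W^{1,p}_{\rm loc}(U)$ is {\it admissible} in $U$ if it is nonnegative, it is $p$-harmonic in $\Omega\cap U$, and $\zeta G\in W_0^{1,p}(\Omega\cap U)$ for every $\zeta\in C_0^\infty(U)$. We take $G$ continuous in $\Omega\cap U$ and set $f=G/d$ there. Both $G$ and $f$ are set to $0$ in $U\setminus\Omega$.
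\end{defn}

Let $\varphi\in C_0^\infty(U)$ and $t>0$. Testing the equation with $\varphi\min\{G/t,1\}$ gives
\begin{equation}\label{level}
-\int|\nabla G|^{p-2}\nabla G\cdot\nabla\varphi=\frac1t\int_{\{G<t\}}\varphi\,|\nabla G|^p-\int\Big(1-\frac Gt\Big)_+|\nabla G|^{p-2}\nabla G\cdot\nabla\varphi.
\end{equation}
The last integral vanishes as $t\to0$. Thus $G$ is a subsolution in $U$, and the left-hand side equals $\int\varphi\,d\mu$ for a Radon measure $\mu\ge0$ supported on $\partial\Omega$. This is the {\it $p$-harmonic measure} of $G$.

For the following standard facts see \cite{HKM,Le}. Subsolutions satisfy the Caccioppoli inequality and are locally bounded, so that for $\overline{B_{2r}(x)}\subset U$ and $1\le\gamma\le p$
\begin{equation}\label{standard}
\sup_{B_r(x)}G^\gamma\le\frac C{r^N}\int_{B_{2r}(x)}G^\gamma,\qquad\mu(B_r(x))\le Cr^{N-p}\sup_{B_{2r}(x)}G^q.
\end{equation}
In $\Omega\cap U$, the function $G$ satisfies Harnack's inequality and $C^{1,\alpha}$ estimates, and it is smooth where $\nabla G\ne0$. In particular, $|\nabla G(x)|\le Cf(x)$ whenever $B_{d(x)}(x)\subset U$.

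For $\xi\in\partial\Omega\cap U$ we measure the growth of $G$ by
\[
s(\xi,r)=\frac1r\sup_{B_r(\xi)}G,\qquad M(\xi)=\limsup_{r\to0}s(\xi,r),
\]
and we define the Borel set
\[
\Sigma=\{\xi\in\partial\Omega\cap U\,:\,0<M(\xi)<\infty\}.
\]

\subsection{Rescaling}
A pair $(\Omega,G)$ is {\it normalized} if $0\in\partial\Omega$, inequality \eqref{H} holds in $B_{16}$ with $\Lambda=1$, and $G$ is admissible in $B_{16}$ with $G\le1$. In this case $|\nabla G|\le Cf$ in $\Omega\cap B_8$.

In the general case, let $\xi\in\partial\Omega$, $B_{16r}(\xi)\subset U$ and $\Lambda r^p\le1$. If $G\le S$ in $B_{16r}(\xi)$, then the pair
\begin{equation}\label{rescale}
\widetilde\Omega=\frac{\Omega-\xi}r,\qquad\widetilde G(x)=\frac{G(\xi+rx)}S
\end{equation}
is normalized. We have $\widetilde\mu=r^{p-N}S^{-q}\mu(\xi+r\,\cdot)$ and $\widetilde M=(r/S)\,M(\xi+r\,\cdot)$.

\section{A weighted estimate and its consequences}\label{sec3}

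We start with a pointwise inequality. Its scalar case with $a=1$ is akin to those used to compute the norm of the Ces\`aro operator minus the identity, see \cite{Ja}.

\begin{lemma}\label{pointwise}
There is $a_0\in[1-\frac1{2(N-1)},1)$, depending only on $N$ and $p$, such that for $a_0\le a\le1$, $b=q+a$ and $X,Y\in\R^N$
\[
|bX-aY|^p\le q^p|Y|^p+p\,q^q\,b\,|X|^{p-2}X\cdot(X-Y)-c\,(1-a)\,|Y|^{p-2}|X-Y|^2.
\]
\end{lemma}

\begin{proof}
Let $D_a(X,Y)$ be the sum of the first two terms on the right, minus the left-hand side. For $p=2$ we have $D_a=(1-a^2)|X-Y|^2$, so we assume $p>2$.

We first show that $D_1>0$ for $X\ne Y$. For fixed $|X|$ and $|Y|$, it is a concave function of $X\cdot Y$, so it is enough to consider parallel vectors. The case $X=0$ follows from $q>1$. By homogeneity, we are left with showing that
\[
\psi(y)=q^p|y|^p+p^2q^q(1-y)-|p-y|^p>0,\qquad\mbox{for }y\in\R\setminus\{1\}.
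\]
We have $\psi(1)=\psi'(1)=0$. Put $\varrho=q^{1/(p-2)}$ and $\kappa=q\varrho^2>q$. The sign of $\psi''$ is that of $\kappa|y|-|p-y|$, which is negative exactly between $y_-=-p/(\kappa-1)$ and $y_+=p/(\kappa+1)<1$. Hence it suffices to prove $\psi'(y_-)<0$, for then $\psi'$ has the sign of $y-1$. Now
\[
\psi'(y_-)=p^2q^q\left[\Big(\frac{p\,\varrho}{\kappa-1}\Big)^{p-2}-1\right],
\]
which is negative if and only if $q(\varrho-1)>1+1/\varrho$. With $\tau=2/p\in(0,1)$, we have $\log\varrho=(\log q)/(q-1)>2/(q+1)=\tau$. Therefore
\[
q(\varrho-1)>\frac{2-\tau}\tau\Big(\tau+\frac{\tau^2}2\Big)=2-\frac{\tau^2}2>2-\frac\tau{1+\tau}>1+\frac1\varrho,
\]
as desired.

Next, for $|Y|=1$ a Taylor expansion gives, uniformly in $a$,
\[
D_a(Y+W,Y)=\frac p2\,q^{p-2}\,b\,(q-a)\big(|W|^2+(p-2)(W\cdot Y)^2\big)+O(|W|^3),
\]
and $q-a\ge p-2>0$. On the compact set $|X|+|Y|=1$, we use this near the diagonal and the positivity of $D_1$ elsewhere. By homogeneity, $D_a\ge c\,(|X|+|Y|)^{p-2}|X-Y|^2$ for all $a$ close enough to $1$.
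\end{proof}

We fix once and for all $a_1=(1+a_0)/2$.

\begin{prop}\label{weighted}
Let $(\Omega,G)$ be normalized. For every $a\in[a_0,1]$ and every $1$-Lipschitz function $\rho\ge0$, we have
\begin{equation}\label{stop}
\int_{B_8\cap\{0<2d\le\rho\}}\frac{G^{q+a}}{\rho^a\,d^p}\,dx\le C.
\end{equation}
Moreover,
\begin{equation}\label{square}
\int_{\Omega\cap B_8}d\,\big|\nabla f^{\frac{q+a_1}2}\big|^2\,dx\le C.
\end{equation}
\end{prop}

\begin{proof}
By Fatou's Lemma, \eqref{H} extends to $W_0^{1,p}(\Omega\cap B_{16})$. Together with the Caccioppoli inequality, this gives
\begin{equation}\label{basic}
\int_{B_9}\big(|\nabla G|^p+f^p\big)\le C.
\end{equation}
Take $\zeta\in C_0^\infty(B_9)$ with $0\le\zeta\le1$ and $\zeta=1$ on $B_8$. For $\tau>0$ and $b=q+a$, we set on $\{G>0\}$
\[
\delta=\max\{d,\rho,\tau\},\qquad m=\frac{G^b}{\delta^a},\qquad X=\frac{\nabla G}G,\qquad Y=\frac{\nabla\delta}\delta.
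\]
The integrals below are taken over this set. Since $|Y|\le1/\delta\le1/d$ and $a\le1$, we have $m\le1+f$, $m|X|^q\le(1+f)|\nabla G|^q$ and $m|Y|^q\le1+f^p$. Hence \eqref{basic} yields
\begin{equation}\label{errors}
\int_{B_9}m\,\big(1+|X|^q+|Y|^q\big)\le C.
\end{equation}

We test the equation with $\zeta^p\delta^{-a}((G+\sigma)^a-\sigma^a)$ and let $\sigma\searrow0$. By monotone and dominated convergence, $\zeta^pG^{a-1}|\nabla G|^p$ is integrable and
\begin{equation}\label{flux}
a\int\zeta^pm\,|X|^{p-2}X\cdot(X-Y)=-p\int\zeta^qm\,|X|^{p-2}X\cdot\nabla\zeta\le C.
\end{equation}
The same integrability shows that $u=\zeta\,m^{1/p}$ belongs to $W_0^{1,p}(\Omega\cap B_{16})$. Its gradient satisfies
\[
p^p|\nabla u|^p\le\zeta^pm\,|bX-aY|^p+C\,m\,\big(1+|X|^q+|Y|^q\big).
\]
We insert $u$ in \eqref{H}, and use \eqref{errors}, Lemma \ref{pointwise} and \eqref{flux}. This gives
\[
q^p\int\frac{\zeta^pm}{d^p}\le q^p\int\zeta^pm\,|Y|^p-c\,(1-a)\int\zeta^pm\,|Y|^{p-2}|X-Y|^2+C.
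\]
All the terms are finite, because $\delta\ge\tau$. The two leading terms have the same coefficient, and so
\[
\int_{B_8}m\Big(\frac1{d^p}-\frac1{\delta^p}\Big)+(1-a)\int_{B_8}m\,|Y|^{p-2}|X-Y|^2\le C.
\]
The first integrand is nonnegative, and is at least $m/(2d^p)$ where $2d\le\rho$. Letting $\tau\to0$ gives \eqref{stop}. If $\rho=0$, the second integrand equals $d\,f^b|\nabla\log f|^2$ a.e.\ on $\{d>\tau\}$. Taking $a=a_1$ and letting $\tau\to0$ gives \eqref{square}.
\end{proof}

\begin{cor}\label{packing}
Let $(\Omega,G)$ be normalized and $a\in[a_0,1]$. For every $\eps>0$,
\begin{equation}\label{layer}
\int_{B_8\cap\{d\le\eps\}}f^{q+a}\le C\eps,\qquad\int_{B_8\cap\{d\le\eps\}}|\nabla G|^p\le C\eps.
\end{equation}
If $\xi_i\in\partial\Omega$ and the balls $B_{6r_i}(\xi_i)$ are disjoint and contained in $B_8$, then
\begin{equation}\label{pack}
\sum_ir_i^{N-1}s(\xi_i,r_i)^{q+a}\le C.
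\end{equation}
\end{cor}

\begin{proof}
For \eqref{layer}, take $\rho\equiv2\eps$ in \eqref{stop} and recall that $|\nabla G|\le Cf$. For \eqref{pack}, take $\rho=\sum_i(6r_i-|x-\xi_i|)_+$. On $B_{2r_i}(\xi_i)$ we have $2d\le4r_i\le\rho\le6r_i$. By \eqref{standard},
\[
r_i^{N-1}s(\xi_i,r_i)^{q+a}\le\frac C{r_i^{p+a}}\int_{B_{2r_i}(\xi_i)}G^{q+a}\le C\int_{\Omega\cap B_{2r_i}(\xi_i)}\frac{G^{q+a}}{\rho^ad^p}.
\]
We conclude by summing over $i$.
\end{proof}

\begin{lemma}[Compactness]\label{compact}
Let $(\Omega_j,G_j)$ be normalized. Along a subsequence, $d_{\Omega_j}\to d_{\Omega_\infty}$ locally uniformly for some open set $\Omega_\infty\not\ni0$, and $G_j\to G_\infty$ both in $C^1_{\rm loc}(\Omega_\infty\cap B_8)$ and strongly in $W^{1,p}_{\rm loc}(B_8)$. The limit vanishes outside $\Omega_\infty$, and $\mu_j\rightharpoonup\Delta_pG_\infty$.
\end{lemma}

\begin{proof}
The first two convergences follow from the Ascoli--Arzel\`a Theorem and the interior estimates. For $j$ large we have $B_8\cap\{d_{\Omega_\infty}\le\eps\}\subset\{d_{\Omega_j}\le2\eps\}$. By \eqref{layer}, the integral of $G_j^p+|\nabla G_j|^p$ over this set is at most $C\eps$. The remaining claims follow.
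\end{proof}

\section{Points of linear growth}\label{sec4}

\begin{lemma}\label{size}
Let $(\Omega,G)$ be normalized and let $F=\partial\Omega\cap\overline{B_2}$. Then
\begin{equation}\label{Mp}
\int_{F\cap\Sigma}M^p\,d\HH\le C.
\end{equation}
Moreover, let $0<\gamma<p$ and let $\lambda$ be a Radon measure on $B_8$ such that
\begin{equation}\label{growth}
\lambda(B_r(\xi))\le Cr^{N-1}s(\xi,2r)^\gamma,\qquad\mbox{for }\xi\in F,\ 0<r\le1.
\end{equation}
Then:
\begin{enumerate}
\item[(i)] $\lambda(F\cap\{M>T\})\le CT^{\gamma-p}$, for every $T\ge60$;
\item[(ii)] $\lambda\le CM^\gamma\HH$ on $F\cap\Sigma$;
\item[(iii)] if $\gamma>q+a_0$, then $\lambda(F\cap\{M=0\})=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each point of $F\cap\{M>T\}$ is the center of arbitrarily small balls with $s>T$. The Vitali lemma and \eqref{pack} with $a=1$ give $T^p\HH(F\cap\{M>T\})\le C$. We can apply this argument simultaneously to finitely many compact sets $F_n\subset F\cap\{2^n<M\le2^{n+1}\}$, using balls so small that those for different $n$ do not meet. This gives $\sum_n2^{np}\HH(F_n)\le C$, and \eqref{Mp} follows by inner regularity.

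(i) For $\xi\in F\cap\{M>T\}$, let $r_\xi=\sup\{r\le1:s(\xi,r)>T\}$. Since $G\le1$, we have $r_\xi\le1/T$. Choose $r\in(r_\xi/2,r_\xi]$ with $s(\xi,r)>T$, and note that $s(\xi,60r)\le T$. By the Vitali lemma, we select disjoint balls $B_{6r_i}(\xi_i)$ of this kind such that the balls $B_{30r_i}(\xi_i)$ cover the set. Then
\[
\lambda(F\cap\{M>T\})\le CT^\gamma\sum_ir_i^{N-1}\le CT^{\gamma-p}\sum_ir_i^{N-1}s(\xi_i,r_i)^p\le CT^{\gamma-p}.
\]

(ii) This follows from (A), since $\Theta^*(\lambda,\cdot)\le CM^\gamma$.

(iii) For $\theta>0$, let $E_n$ be the set of $\xi\in F$ with $s(\xi,r)\le\theta$ for all $r\le1/n$. For small $r$, cover $E_n$ by the balls $B_r(\xi_i)$, where $\{\xi_i\}$ is a maximal $r$-separated subset of $E_n$. The balls $B_{12r}(\xi_i)$ split into at most $C$ disjoint families. Thus \eqref{pack} with $a=a_0$ gives
\[
\lambda(E_n)\le C\,\theta^{\gamma-q-a_0}\sum_ir^{N-1}s(\xi_i,2r)^{q+a_0}\le C\,\theta^{\gamma-q-a_0}.
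\]
Let $n\to\infty$ and then $\theta\to0$.
\end{proof}

By \eqref{standard}, the measure $\mu$ satisfies \eqref{growth} with $\gamma=q$. After rescaling, we see that whenever \eqref{H} holds and $G$ is admissible in $U$,
\begin{equation}\label{upper}
\mu(\{M=\infty\})=0,\qquad\mu\le CM^q\,\HH\quad\mbox{on }\Sigma.
\end{equation}
We now use \eqref{square} to describe $G$ near the points of $\Sigma$.

\begin{lemma}[Blow-ups]\label{blow}
Assume \eqref{H} and let $G$ be admissible in $U$. For $\HH$-a.e.\ $\xi\in\Sigma$ the following facts hold.
\begin{enumerate}
\item[(i)] Every sequence $r_j\to0$ has a subsequence along which $G_j=G(\xi+r_j\,\cdot)/r_j$ converges, locally uniformly and in $W^{1,p}_{\rm loc}(\R^N)$, to
\begin{equation}\label{two}
G_\infty(x)=\alpha\,(x\cdot e-h_1)_++\beta\,(x\cdot e+h_2)_-,
\end{equation}
with $|e|=1$ and $\alpha,\beta,h_1,h_2\ge0$. Every compact subset of $\{G_\infty>0\}$ is eventually contained in $(\Omega-\xi)/r_j$. The corresponding blow-up of $\mu$ is
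\[
\mu_\infty=\alpha^q\,\HH|_{\{x\cdot e=h_1\}}+\beta^q\,\HH|_{\{x\cdot e=-h_2\}}.
\]
\item[(ii)] If $r_j\to0$ and $s(\xi,r_j)\ge t$, then $\liminf_jr_j^{1-N}\mu(B_{2r_j}(\xi))\ge c\,t^q$.
\end{enumerate}
Consequently,
\begin{equation}\label{lower}
\mu\ge c\,M^q\,\HH\quad\mbox{on }\Sigma.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{square}, the measure $\sigma=1_\Omega\,d\,|\nabla f^{(q+a_1)/2}|^2dx$ is locally finite in $U$. It gives no mass to $\Sigma$, so (A) implies $\Theta^*(\sigma,\xi)=0$ for $\HH$-a.e.\ $\xi\in\Sigma$. Fix such a point.

Since $M(\xi)<\infty$, the functions $G_j$ are locally uniformly bounded. We apply Lemma \ref{compact} on larger and larger balls, and obtain limits $\Omega_\infty$ and $G_\infty$. Let $d_j$ be the distance function of $(\Omega-\xi)/r_j$. For every $R>0$,
\[
\int_{B_R\cap\{d_j>0\}}d_j\,\big|\nabla(G_j/d_j)^{\frac{q+a_1}2}\big|^2=r_j^{1-N}\sigma(B_{Rr_j}(\xi))\to0.
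\]
Hence, on each component $D$ of $\Omega_\infty$, we have $G_\infty=\alpha\,d_{\Omega_\infty}$ for a constant $\alpha\ge0$.

Suppose $\alpha>0$. Then $G_\infty$ is $p$-harmonic in $D$ with $|\nabla G_\infty|=\alpha$, so it is harmonic. From $0=\Delta|\nabla G_\infty|^2=2|D^2G_\infty|^2$ we see that it is affine. As it is positive in $D$ and tends to $0$ on $\partial D$, the set $D$ is a half-space, and $0\notin D$. There can be at most two disjoint half-spaces, and they have opposite normals. This proves \eqref{two}.

The convergence is locally uniform in $\{G_\infty>0\}\subset\Omega_\infty$. If $G_\infty(x)=0$, then \eqref{standard} gives $\limsup_j\sup_{B_\eps(x)}G_j\le C(\alpha+\beta)\eps$ for every $\eps>0$. So the convergence is locally uniform in $\R^N$, and (i) follows.

In the situation of (ii), every limit has $\sup_{B_1}G_\infty\ge t$. One of the two slopes is then at least $t$, with the corresponding hyperplane meeting $B_1$. Thus $\mu_\infty(B_2)\ge ct^q$, which proves (ii). In particular $\Theta^*(\mu,\xi)\ge cM(\xi)^q$, and (A) gives \eqref{lower}.
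\end{proof}

\section{Nondegeneracy}\label{sec5}

So far nothing prevents $\Sigma$ from being empty. We now prove that it carries all of $\mu$. In this section $a=a_1$ and $b=q+a<p$.

\begin{lemma}\label{bochner}
Let $(\Omega,G)$ be normalized, and let $\nu$ be a weak limit in $B_8$ of the measures $\nu_\eps=\eps^{-1}f^b\,1_{\{d\le2\eps\}}\,dx$ along a sequence $\eps\to0$. Then
\[
\mu(B_{1/2})\le C\,\nu(\overline{B_2})^{\frac qb}.
\]
\end{lemma}

\begin{proof}
{\it Part 1: a subsolution.} On the open set $O=\{x\in\Omega\cap B_{16}:\nabla G(x)\ne0\}$, put
\[
g=|\nabla G|,\qquad n=\frac{\nabla G}g,\qquad\AAA=I+(p-2)\,n\otimes n,\qquad\LL\phi=\operatorname{div}(g^{p-2}\AAA\nabla\phi).
\]
Then $\LL G=0$ and $\LL\,\partial_iG=0$. It follows that
\[
\LL g^a=a\,g^{p+a-4}\Big[|D^2G|^2+(p-2)|\nabla g|^2-(2-a)\,\AAA\nabla g\cdot\nabla g\Big].
\]
At a given point, choose coordinates with $n=e_N$, and write $W=(\partial_{ij}G)_{i,j<N}$ and $v=(\partial_{iN}G)_{i<N}$. The equation reads $\operatorname{tr}W=-q\,\partial_{NN}G$, and the bracket equals
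\[
|W|^2-(1-a)\,q\,(\partial_{NN}G)^2+(p-2+a)|v|^2.
\]
We have $q^2(\partial_{NN}G)^2\le(N-1)|W|^2$ and $1-a\le\frac1{2(N-1)}$. Therefore the bracket is at least $c\,|D^2G|^2$.

Take $\chi\in C_0^\infty(B_2)$ with $0\le\chi\le1$ and $\chi=1$ on $B_1$. Since $|\nabla(g^{p-2}\AAA)|\le Cg^{p-3}|D^2G|$, we obtain
\[
\LL(\chi^2g^a)\ge g^{p-2+a}\left(c\,\chi^2\frac{|D^2G|^2}{g^2}-C\chi\frac{|D^2G|}g-C\right)\ge-C_1\,g^{p-2+a}.
\]
On the other hand, $\LL G^a=-a(1-a)\,q\,G^{a-2}g^p$. Choose $L\ge1$ with $L\,a(1-a)\,q\ge C_1+1$, and set
\[
z=(\chi^2g^a-L\,G^a)_+.
\]
Where $z>0$ we have $g>G$, and so $g^{p-2+a}\le G^{a-2}g^p$. By the strong minimum principle, the support of $z$ relative to $\Omega\cap B_{16}$ is contained in $O$. Hence $z$ is locally Lipschitz in $\Omega\cap B_{16}$, and Kato's inequality gives, in the weak sense,
\begin{equation}\label{sub}
\LL z\ge G^{a-2}g^p\,1_{\{z>0\}}.
\end{equation}

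{\it Part 2: integration by parts.} Let $\eta=\min\{(2d/\eps-1)_+,1\}$ and $E=\{\eps/2\le d\le\eps\}\cap\operatorname{supp}\chi$. We test \eqref{sub} with $\eta G$, and the equation $\LL G=0$ with $\eta z$. This gives
\[
\int_{\{z>0\}}\eta\,G^{a-1}g^p\le\int g^{p-2}\AAA(z\nabla G-G\nabla z)\cdot\nabla\eta\le\frac C\eps\int_E\big(z\,g^q+G\,g^{p-2}|\nabla z|\big).
\]
Let $x\in E$. On $B_{\eps/4}(x)$ the function $f$ is comparable to $f(x)$, while $g\le Cf$ and $z\le Cf^a$. The Caccioppoli inequality for the nonnegative subsolution $z$ gives
\[
\int_{B_{\eps/8}(x)}g^{p-2}|\nabla z|^2\le\frac C{\eps^2}\int_{B_{\eps/4}(x)}g^{p-2}z^2\le C\eps^{N-2}f(x)^{p-2+2a}.
\]
By the Cauchy--Schwarz inequality,
\[
\int_{B_{\eps/8}(x)}\big(z\,g^q+G\,g^{p-2}|\nabla z|\big)\le C\eps^Nf(x)^b\le C\int_{B_{\eps/8}(x)}f^b.
\]
We sum over a covering of $E$ with bounded overlap. For small $\eps$, all the balls are contained in $B_2\cap\{d\le2\eps\}$. In the limit,
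\[
J:=\int_{\{z>0\}}G^{a-1}g^p\le C\,\nu(\overline{B_2}).
\]

{\it Part 3: conclusion.} On $B_1\cap\{z=0\}$ we have $g\le L^{1/a}G$. We use \eqref{level} with a cut-off between $B_{1/2}$ and $B_1$, together with the inequality $g^q\le g^p/t+t^q$. For every $t>0$ we get
\[
\mu(B_{1/2})\le Ct^q+\frac Ct\int_{B_1\cap\{G<t\}}g^p\le Ct^q+Ct^{-a}J.
\]
Optimizing in $t$ ends the proof.
\end{proof}

\begin{prop}\label{big}
There is $\gamma_0=\gamma_0(N,p)>0$ such that every normalized pair satisfies
\[
\mu(B_{1/2})\le C\,\mu(\Sigma\cap\overline{B_2})^{\gamma_0}.
\]
\end{prop}

\begin{proof}
By \eqref{layer}, a measure $\nu$ as in Lemma \ref{bochner} exists, and it is supported on $\partial\Omega$. We apply \eqref{layer} after the rescaling \eqref{rescale} with radius $r/8$. This shows that each $\nu_\eps$, and hence $\nu$, satisfies \eqref{growth} with $\gamma=b$.

Since $q+a_0<b<p$, Lemma \ref{size} shows that in $\overline{B_2}$ the measure $\nu$ charges neither $\{M=\infty\}$ nor $\{M=0\}$. Then Lemma \ref{size} (ii), H\"older's inequality, \eqref{Mp} and \eqref{lower} give
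\[
\nu(\overline{B_2})\le C\int_{\Sigma\cap\overline{B_2}}M^{q+a}\,d\HH\le C\left(\int_{\Sigma\cap\overline{B_2}}M^q\,d\HH\right)^{1-a}\le C\,\mu(\Sigma\cap\overline{B_2})^{1-a}.
\]
We conclude by Lemma \ref{bochner}, with $\gamma_0=(1-a)q/b$.
\end{proof}

\begin{prop}\label{carry}
Assume \eqref{H} and let $G$ be admissible in $U$. Then $\mu(U\setminus\Sigma)=0$.
\end{prop}

\begin{proof}
By \eqref{upper}, we only need to show that $\mu(\{M=0\})=0$. Suppose otherwise. By the differentiation theorem, there is $\xi$ with $M(\xi)=0$ such that
\begin{equation}\label{dens}
\lim_{r\to0}\frac{\mu(\Sigma\cap\overline{B_r(\xi)})}{\mu(\overline{B_r(\xi)})}=0,\qquad\liminf_{r\to0}\frac{\mu(B_r(\xi))}{r^N}>0.
\end{equation}
Put $S(r)=\sup_{B_r(\xi)}G$. By \eqref{standard}, there are $r_0,c_0>0$ such that $c_0\,r^{p/q}\le S(r)\le r$ for $r\le r_0$.

We select good scales by the classical device of P\'olya peaks. The function $\phi(t)=\max\{t,t^3\}$ satisfies $\phi(tt')\le\phi(t)\phi(t')$. For $\varrho_j\to0$, choose $r_j\in(0,r_0]$ at which the bounded function $r\mapsto S(r)/\phi(r/\varrho_j)$ is at least half its supremum. Then
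\[
S(tr_j)\le2\,\phi(t)\,S(r_j),\qquad\mbox{for }0<t\le r_0/r_j.
\]
Also $r_0(\varrho_j/r_j)^3\ge S(r_j)/\phi(r_j/\varrho_j)\ge c_0\,\varrho_j^{p/q}/2$. Since $p/q\le2$, this forces $r_j\to0$.

For $j$ large, the functions
\[
G_j(x)=\frac{G(\xi+4r_jx)}{2\cdot64^3\,S(r_j)}
\]
give normalized pairs. They satisfy $\sup_{B_{1/4}}G_j\ge c$ and $G_j(x)\le C|x|$ in $B_{1/4}$. Since $\mu_j(\overline{B_2})\le C$, the first relation in \eqref{dens} gives $\mu_j(\Sigma_j\cap\overline{B_2})\to0$. By Proposition \ref{big}, $\mu_j(B_{1/2})\to0$.

The limit $G_\infty$ of Lemma \ref{compact} is therefore $p$-harmonic in $B_{1/2}$. It is nonnegative and vanishes at the origin, so it vanishes identically there. By \eqref{standard} we get $\sup_{B_{1/4}}G_j\to0$, a contradiction.
\end{proof}

\section{Rigidity theorems}\label{sec6}

\subsection{Structure of the $p$-harmonic measure}

\begin{thm}\label{main}
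Let $N\ge2$ and $2\le p<\infty$. Let $\Omega\subsetneq\R^N$ be an open set which satisfies \eqref{H} in an open set $U$. Let $G$ be admissible in $U$, with $p$-harmonic measure $\mu$. Then:
\begin{enumerate}
\item[(i)] the set $\Sigma\subset\partial\Omega$ is rectifiable, and $\mu=k\,\HH^{N-1}|_\Sigma$ with $cM^{p-1}\le k\le CM^{p-1}$;
\item[(ii)] if $\xi\in\partial\Omega$, $B_{8r}(\xi)\subset U$ and $\Lambda r^p\le1$, then
\[
\int_{\Sigma\cap B_r(\xi)}k^{\frac p{p-1}}\,d\HH^{N-1}\le C\,r^{N-1-p}\sup_{B_{8r}(\xi)}G^p;
\]
\item[(iii)] for $\mu$-a.e.\ $\xi$ there are a unit vector $e$ and numbers $\alpha>0$, $\beta\ge0$ such that
\[
G(\xi+x)=\alpha\,(x\cdot e)_++\beta\,(x\cdot e)_-+o(|x|),\qquad\mbox{as }x\to0.
\]
Moreover, for every $\theta>0$ there is $r>0$ such that
\[
\{\xi+x\,:\,|x|<r,\ x\cdot e>\theta|x|\}\subset\Omega.
\]
\end{enumerate}
\end{thm}

\begin{proof}
Proposition \ref{carry}, \eqref{upper} and \eqref{lower} give $\mu=k\,\HH|_\Sigma$, with $k$ comparable to $M^q$. Then (ii) follows from \eqref{Mp} by rescaling. Observe also that $\Theta^*(\mu,\cdot)<\infty$ on $\Sigma$, and that Lemma \ref{blow} applies at $\mu$-a.e.\ point. It remains to verify the other assumptions of (B).

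{\it Part 1: lower density.} We claim that
\begin{equation}\label{liminf}
\liminf_{r\to0}s(\xi,r)>0,\qquad\mbox{for $\mu$-a.e.\ }\xi.
\end{equation}
It is enough to prove this when Lemma \ref{blow} applies at $\xi$ and, for some rational $\theta>0$, the point $\xi$ belongs to $E=\{M>\theta\}$ and is a $\mu$-density point of $E$.

Suppose the lower limit is $0$, and take $0<t<\theta/960$. Along the radii $16^{-n}$, the lower limit of $s(\xi,\cdot)$ is $0$ and its upper limit exceeds $t$. Hence there are $r_j\to0$ with
\[
s(\xi,16r_j)\le t<s(\xi,r_j).
\]
We rescale as in \eqref{rescale} with $S=16\,t\,r_j$, and apply Lemma \ref{size} (i) with $T=\theta/(16t)$. Together with Lemma \ref{blow} (ii), this gives for $j$ large
\[
\mu(E\cap B_{2r_j}(\xi))\le C\,\frac t\theta\,t^q\,r_j^{N-1},\qquad\mu(B_{2r_j}(\xi))\ge c\,t^q\,r_j^{N-1}.
\]
For small $t$, this contradicts the choice of $\xi$ as a density point. Thus \eqref{liminf} holds.

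By Lemma \ref{blow} (ii), we get $\Theta_*(\mu,\xi)>0$ for $\mu$-a.e.\ $\xi$. Moreover, no limit \eqref{two} vanishes in a neighborhood of the origin. Up to changing the sign of $e$, we can thus assume $\alpha>0$ and $h_1=0$.

{\it Part 2: flatness.} We must exclude two distinct hyperplanes in \eqref{two}. Consider the stress tensor
\[
\mathbf T(G)=|\nabla G|^p\,I-p\,|\nabla G|^{p-2}\,\nabla G\otimes\nabla G.
\]
It vanishes a.e.\ outside $\Omega$. It is divergence-free in $\Omega\cap U$, since $G$ locally minimizes the $p$-Dirichlet integral there and so is stationary for inner variations. Let $\eta=\min\{(2d/\eps-1)_+,1\}$. For a normalized pair and $\Phi\in C_0^\infty(B_8;\R^N)$, estimate \eqref{layer} gives
\[
\left|\int\mathbf T(G):D\Phi\right|=\lim_{\eps\to0}\left|\int\eta\,\mathbf T(G):D\Phi\right|=\lim_{\eps\to0}\left|\int\mathbf T(G)\nabla\eta\cdot\Phi\right|\le C\,\|\Phi\|_{L^\infty}.
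\]
By rescaling, $\operatorname{div}\mathbf T(G)$ is a vector-valued Radon measure in $U$. By the differentiation theorem, for $\mu$-a.e.\ $\xi$ there is $V=V(\xi)\in\R^N$ such that
\[
|\operatorname{div}\mathbf T(G)-V\mu|(B_r(\xi))=o\big(\mu(B_r(\xi))\big)=o(r^{N-1}).
\]
The convergence in Lemma \ref{blow} is strong in $W^{1,p}_{\rm loc}$. Hence every limit $G_\infty$ at $\xi$ satisfies $\operatorname{div}\mathbf T(G_\infty)=V\mu_\infty$. Explicitly,
\begin{equation}\label{stress}
-q\,\Big(\alpha^p\,\HH|_{\{x\cdot e=0\}}-\beta^p\,\HH|_{\{x\cdot e=-h_2\}}\Big)\,e=\Big(\alpha^q\,\HH|_{\{x\cdot e=0\}}+\beta^q\,\HH|_{\{x\cdot e=-h_2\}}\Big)\,V.
\end{equation}
If $\beta>0$ and $h_2>0$, this gives $V=-q\,\alpha\,e=q\,\beta\,e$, which is absurd. Therefore
\[
G_\infty=\alpha\,(x\cdot e)_++\beta\,(x\cdot e)_-,\qquad\mu_\infty=(\alpha^q+\beta^q)\,\HH|_{e^\perp}.
\]

{\it Part 3: conclusion.} By (B), the measure $\mu$ is carried by a rectifiable set. Since $k>0$ on $\Sigma$, this proves (i).

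Also by (B), at $\mu$-a.e.\ $\xi$ the measure $\mu_\infty$ does not depend on the sequence $r_j$. Fix a unit normal $e$ to its support. By \eqref{stress}, the slopes of any limit $G_\infty$ in the directions $e$ and $-e$ satisfy
\[
\alpha^q+\beta^q=k(\xi),\qquad q\,(\alpha^p-\beta^p)=-k(\xi)\,V\cdot e.
\]
Along the first curve $\alpha^p-\beta^p$ is strictly increasing in $\alpha$, so these equations determine $(\alpha,\beta)$. Thus $G(\xi+r\,\cdot)/r$ converges locally uniformly as $r\to0$, and we orient $e$ so that $\alpha>0$. This is the expansion in (iii). Finally, by Lemma \ref{blow} (i), the compact set $\{1/2\le|x|\le1,\ x\cdot e\ge\theta|x|\}$ lies in $(\Omega-\xi)/r$ for all small $r$. This gives the cone.
\end{proof}

\begin{rem}
The theorem cannot assert that all of $\partial\Omega$ is rectifiable: a disjoint union of balls satisfies \eqref{H}, and its boundary may have positive volume. The converse fails as well, because of sectors with a large angle \cite{D1}. Lemma \ref{pointwise} is false for $p<2$, as one sees with $X=0$ and $a=1$, and we do not treat that range.
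\end{rem}

\subsection{Unrectifiable boundaries}

\begin{cor}\label{piece}
Let $2\le p<\infty$ and assume \eqref{H}. Let $B\Subset U$ be a ball which meets $\Omega$, and such that $B\setminus\Omega$ has positive $p$-capacity. Then there is a Lipschitz graph $\Gamma$ with
\[
\HH^{N-1}(\Gamma\cap\partial\Omega\cap B)>0.
\]
In particular, if $\R^N\setminus\Omega$ has positive $p$-capacity and $\partial\Omega$ is purely unrectifiable, then $\mathfrak h_p(\Omega)<c_p$.
\end{cor}

\begin{proof}
Take a closed ball $B'\subset\Omega\cap B$. Let $G$ minimize the $p$-Dirichlet integral among the functions of $W_0^{1,p}(\Omega\cap B)$ equal to $1$ on $B'$. It is admissible in the connected set $B\setminus B'$.

If $\mu=0$, then $G$ agrees a.e.\ in $B\setminus B'$ with a continuous, positive $p$-harmonic function. But the quasicontinuous representative of $G$ vanishes quasi everywhere on $B\setminus\Omega$, see \cite[Chapter 4]{HKM}. This contradicts the capacity assumption. So $\mu\ne0$, and Theorem \ref{main} (i) gives $\Gamma$. For the last claim, note that $\mathfrak h_p(\Omega)\ge c_p$ implies \eqref{H} with $U=\R^N$ and $\Lambda=0$.
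\end{proof}

The {\it weak Hardy constant} of $\Omega$ is the supremum of the numbers $h$ such that \eqref{H} holds with $U=\R^N$, with $h$ in place of $c_p$, and with some $\Lambda=\Lambda(h)$.

\begin{cor}\label{koch}
For every $p\ge2$, the weak Hardy constant of the von Koch snowflake is strictly less than $c_p$.
\end{cor}

\begin{proof}
Place a vertex of the initial triangle at the origin. Near this point, the snowflake $\Omega$ is invariant under $x\mapsto x/3$. Thus there is a small ball $U$, centered at the origin, such that $d(x/3)=d(x)/3$ in $U$.

Suppose that every $h<c_p$ is allowed. For $u\in C_0^\infty(\Omega\cap U)$, we apply the inequality to $u(3^n\,\cdot)$, which replaces $\Lambda(h)$ with $3^{-np}\Lambda(h)$. Letting $n\to\infty$ and then $h\to c_p$, we obtain \eqref{H} in $U$. This contradicts Corollary \ref{piece}, since the von Koch curve is purely unrectifiable.
\end{proof}

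\subsection{The case $p=2$: uniform rectifiability}
We say that $\partial\Omega$ is {\it Ahlfors regular} if $\HH(\partial\Omega\cap B_r(\xi))$ is comparable to $r^{N-1}$, for all $\xi\in\partial\Omega$ and $0<r<\operatorname{diam}\partial\Omega$. We say that $\Omega$ has {\it interior corkscrew points} if, for some $c_0>0$, each such ball contains a point $y$ with $d(y)\ge c_0r$.

\begin{cor}\label{UR}
Let $p=2$ and $N\ge3$. Let $\Omega$ be a bounded connected open set, with Ahlfors regular boundary and interior corkscrew points. If \eqref{H} holds with $U=\R^N$, then $\partial\Omega$ is uniformly rectifiable in the sense of David and Semmes.
\end{cor}

\begin{proof}
Constants here may depend on $\Omega$ and $\Lambda$. By \cite[Theorem 1.1]{HLMN}, it suffices to check the following. For each ball $B_r(\xi)$ as above, the harmonic measure with pole at its corkscrew point $y$ has a density $k^y$ with respect to $\HH$ on $\partial\Omega\cap B_{2r}(\xi)$, and
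\[
\int_{\partial\Omega\cap B_{2r}(\xi)}(k^y)^2\,d\HH\le Cr^{1-N}.
\]
The Green function $G$ with pole $y$ is admissible in $\R^N\setminus\{y\}$, its measure $\mu$ is the harmonic measure, and $G(x)\le C|x-y|^{2-N}$. Cover $\partial\Omega\cap B_{2r}(\xi)$ by a bounded number of balls centered on $\partial\Omega$, with radius $r'$ comparable to $r$ and such that $16r'\le c_0r$ and $\Lambda r'^2\le1$. By Theorem \ref{main} (ii), each of them contributes at most $Cr^{N-3}\,r^{4-2N}=Cr^{1-N}$.
\end{proof}

\appendix
\section{A Jordan domain which just misses the sharp constant}

\begin{ex}\label{example}
Let $N=p=2$. On the unit disc $\mathbb D$, define $\phi$ by $\phi(0)=0$ and
\[
\log\phi'(z)=\kappa\sum_{n\ge1}\frac{z^{2^n}}{\sqrt n}.
\]
For small $\kappa>0$, Becker's univalence criterion shows that $\phi$ maps $\mathbb D$ conformally onto a bounded Jordan domain $\Omega$. For this and the other facts on conformal maps used here, see \cite{Po}.

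The series is lacunary and its coefficients tend to $0$, so $(1-|z|)|\phi''(z)/\phi'(z)|\to0$ as $|z|\to1$. Consequently $\phi'(z+(1-|z|)w)/\phi'(z)\to1$, locally uniformly for $w\in\mathbb D$. By Rouch\'e's Theorem,
\[
\liminf_{|z|\to1}\frac{d(\phi(z))}{(1-|z|)\,|\phi'(z)|}\ge1.
\]
Hardy's inequality in the disc and conformal invariance give, with $z=\phi^{-1}(x)$,
\[
\int_\Omega|\nabla u|^2\,dx\ge\frac14\int_\Omega\frac{u^2}{(1-|z|)^2|\phi'(z)|^2}\,dx,\qquad\mbox{for every }u\in C_0^\infty(\Omega).
\]
Hence, for every $h<1/4$, inequality \eqref{H} holds with $h$ in place of $1/4$ and a suitable $\Lambda$.

On the other hand, the coefficients of the series are not square summable. By Zygmund's theorem on lacunary series \cite[Chapter V]{Zy}, $\log\phi'$ has a finite radial limit at almost no point. When $\phi'$ has a finite nonzero angular limit almost nowhere, harmonic measure is carried by a set of zero length \cite[Chapter 6]{Po}. So Theorem \ref{main} becomes false if $1/4$ is replaced by any smaller constant. It also shows that this domain does not satisfy \eqref{H} near any boundary point.
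\end{ex}

\end{document}
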